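\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CP}[1]{\C\mathrm{P}^{#1}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\moduli}{\mathcal{M}}
\newcommand{\hM}{\widehat{M}}

\title[Symplectic structures on rational threefolds]{On the uniqueness of symplectic\\ structures on rational threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Two symplectic forms on a closed manifold are \emph{deformation equivalent} if they are joined by a path of symplectic forms. They are \emph{isotopic} if the path can be chosen inside one cohomology class. By Moser's theorem, isotopic forms differ by a diffeomorphism which is isotopic to the identity.

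Let $L = \OO(1,1)$ on $Q = \CP{1} \times \CP{1}$, and let $s$ be a holomorphic section of $L^2$ which vanishes transversally. The conic bundle
\begin{equation} \label{eq:fano}
X = \{ \xi\eta = s\zeta^2 \} \subset \PP(L \oplus L \oplus \OO)
\end{equation}
is a rational Fano threefold. Let $\omega$ be a K\"ahler form on it in the class $c_1(X)$.

\begin{theorem} \label{th:fano}
There is a diffeomorphism $\phi$ of $X$, acting trivially on cohomology, such that the monotone symplectic forms $(\phi^k)^*\omega$, $k \in \Z$, are all deformation equivalent, but no two of them are isotopic.
\end{theorem}

These forms are symplectomorphic by construction. On a different threefold even that fails, although the forms can be made isotopic by arbitrarily small perturbations.

\begin{theorem} \label{th:limits}
There is a smooth rational projective threefold $N$, and for each $k = 0,1,2,\dots$ a smooth path $\omega_{k,c}$ $(0 < c \leq 1)$ of symplectic forms on it, with the following properties.
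\begin{enumerate}
\item The class $[\omega_{k,c}]$ does not depend on $k$. Each $\omega_{0,c}$ is a K\"ahler form for some complex structure.
\item For every $c<1$, $\omega_{k,c}$ is isotopic to $\omega_{0,c}$.
\item No two of the forms $\omega_{k,1}$ are symplectomorphic. If $k \geq 1$, then $\omega_{k,1}$ is not a K\"ahler form for any complex structure.
\end{enumerate}
\end{theorem}

Both results concern the question of whether a symplectic form on a simply connected six-manifold is determined by its cohomology class together with its deformation class. The answer is no, whether `determined' is understood up to isotopy or up to symplectomorphism. Ordinary Gromov--Witten invariants, with which Ruan \cite{ruan} distinguished symplectic structures on algebraic threefolds, are deformation invariants and say nothing about this question.

On rational surfaces, McDuff \cite[Theorem 1.2]{mcduff98} proved that cohomologous deformation equivalent forms are isotopic. Closed monotone four-manifolds are rational \cite{liu,ohta-ono}, so six is the lowest dimension in which rational or monotone counterexamples can exist. The first counterexamples of any kind are also due to McDuff \cite{mcduff87}. She found non-isotopic forms on $S^2 \times S^2 \times T^2$, and non-symplectomorphic ones on an eight-manifold; these manifolds are not simply connected. Seidel \cite{seidel14} used Fukaya categories to obtain simply connected non-symplectomorphic examples of much higher dimension. The work closest to ours is the recent paper of Smith and Ward \cite{smith-ward}. They prove the analogue of Theorem \ref{th:fano} in dimension eight, for the product of $S^2$ with a cubic threefold. We have not found a simply connected six-dimensional example of either phenomenon in the literature.

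Our method comes from Seidel's paper \cite{seidel98} on the automorphisms of $\CP{m} \times \CP{n}$. He observed that the holomorphic spheres in a class $A$ of minimal area persist in any family of symplectic manifolds, and that their existence restricts the ways in which the relations of the cohomology ring can be deformed in the family. The restriction comes from those classes in $H^2$ which vanish on $A$, and one never has to determine the parametrized moduli space. We apply this to one-parameter families. In that form, the argument shows that a minimal class singles out a preferred reason for a relation to hold, namely a lift of a certain homology class to a circle bundle. For Theorem \ref{th:fano} we show that $\phi$ moves this lift. For Theorem \ref{th:limits} we use a manifold on which different minimal classes give two lifts of the same homology class. Their difference is an invariant of the symplectic form itself. The lifts depend only on the bordism class of the family of spheres, which is the invariant used in \cite{mcduff87} and \cite{smith-ward}.

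Section \ref{sec:rulings} sets up the topology, and section \ref{sec:phi} constructs $\phi$. The forms in Theorem \ref{th:limits} are defined in section \ref{sec:tori}. Holomorphic curves enter in section \ref{sec:curves}; only the classical transversality theory is needed. Section \ref{sec:main} computes the invariant. The last section assembles the proofs and extends the results to higher dimensions.

\section{Rulings and circle bundles} \label{sec:rulings}

All homology and cohomology groups have integer coefficients. A cooriented submanifold of codimension two and its dual class are denoted by the same letter.

Let $M$ be a closed, oriented, simply connected manifold. Fix $x \in H^2(M)$, and let $\hM \to M$ be the principal circle bundle with Euler class $x$. The Gysin sequence reads
\[
H_5(M) \longrightarrow H_3(M) \stackrel{\tau}{\longrightarrow} H_4(\hM) \longrightarrow H_4(M) \stackrel{x \cap}{\longrightarrow} H_2(M).
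\]
Thus a relation $x \cap v = 0$ holds precisely when $v$ lifts to $H_4(\hM)$. If $\dim M = 6$ then $H_5(M) = 0$, and $\tau$ is injective.

\begin{defn}
A \emph{ruling} in the class $A \in H_2(M)$ is an oriented $S^2$-bundle $q: P \to W$ over a closed oriented surface, together with a map $\ev: P \to M$ which takes each fibre to the class $A$. Cobordisms of rulings are defined in the same way, with $W$ replaced by an oriented three-dimensional cobordism. A ruling is \emph{full} if $\ev^*: H^3(M) \to H^3(P)$ is onto. We write
\[
I(P) = \ev_* H_3(P) \subset H_3(M).
\]
\end{defn}

Changing $\ev$ by a homotopy gives a cobordant ruling. In the rest of this section we assume that there is a class $y \in H^2(M)$ with
\begin{equation} \label{eq:relation}
\langle x,A \rangle = 0, \qquad \langle y,A \rangle = -1, \qquad xy = 0.
\end{equation}
The next lemma plays the part of the divisor property in \cite{seidel98}.

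\begin{lemma} \label{th:divisor}
For any ruling in the class $A$, and for any cobordism of such rulings, $\ev^*x = 0$. Hence $\ev$ can be lifted to $\hM$.
\end{lemma}

\proof The class $\ev^*y$ restricts to a generator on each fibre. By the Leray--Hirsch theorem, $H^*(P)$ is a free $H^*(W)$-module with basis $1$, $\ev^*y$. Since $\langle x,A\rangle = 0$, we have $\ev^*x = q^*\bar x$ for some $\bar x \in H^2(W)$. Then $q^*\bar x \cdot \ev^*y = \ev^*(xy) = 0$, and so $\bar x = 0$. \qed

Two lifts of $\ev$ are two sections of $\ev^*\hM \cong P \times S^1$. The difference of their homology classes lies in $H_3(P) \times [S^1]$, and the image of this group in $H_4(\hM)$ is $\tau I(P)$. Therefore the image of $[P]$ under a lift gives a well-defined element
\[
\rho(P) \in H_4(\hM)/\tau I(P).
\]

\begin{prop} \label{th:cobordism}
If $P_0$ and $P_1$ are cobordant full rulings in the class $A$, then $I(P_0) = I(P_1)$ and $\rho(P_0) = \rho(P_1)$.
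\end{prop}

\proof For any ruling, consider the homomorphism
\[
H^3(M) \longrightarrow H_3(M), \qquad \alpha \longmapsto \ev_*\big( q^*q_!\,\ev^*\alpha \cap [P] \big),
\]
where $q_!$ is integration over the fibre. It is a cobordism invariant, because the class $q^*q_!\ev^*\alpha$ extends over any cobordism. The maps $q_!: H^3(P) \to H^1(W)$ and $q^*: H^1(W) \to H^1(P)$ are isomorphisms. So for a full ruling the image of this homomorphism is $I(P)$, which proves the first claim. By Lemma \ref{th:divisor} the whole cobordism lifts to $\hM$. The lifts of $P_0$ and $P_1$ obtained by restriction are homologous, which proves the second claim. \qed

In our applications $x$ is dual to a closed cooriented submanifold $D$. Then $\hM$ is the unit circle bundle of a complex line bundle, which has a section vanishing transversally along $D$ and nowhere else. Dividing this section by its length gives a section $\sigma: M \setminus D \to \hM$. For a ruling which avoids $D$, $\rho(P)$ is represented by $\sigma_*\ev_*[P]$.

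\begin{lemma} \label{th:crossing}
Let $Y \subset M$ be a compact oriented five-dimensional submanifold which is transverse to $D$, with $\partial Y \cap D = \emptyset$. Then $\sigma_*[\partial Y] = \pm\tau[Y \cap D]$.
\end{lemma}

\proof In $M \setminus D$, the cycle $\partial Y$ is homologous to the boundary of a small tubular neighbourhood of $Y \cap D$ in $Y$. Let the radius go to zero. Then $\sigma$ converges to a map which takes each normal circle diffeomorphically to the corresponding fibre of $\hM$. The limiting cycle is the preimage of $Y \cap D$ in $\hM$. \qed

\section{A diffeomorphism of $X$} \label{sec:phi}

In \eqref{eq:fano}, $\PP$ denotes the bundle of lines. Let $h$ be its hyperplane class. The anticanonical class of the ambient space is $3h + 4L$, and $X$ is a smooth divisor in the class $2h + 2L$. Hence $c_1(X) = h + 2L$. This is ample, since $L \oplus L \oplus L^2$ is an ample vector bundle.

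Let $f: X \to Q$ be the projection, and $C = s^{-1}(0)$, which is an elliptic curve. Consider the disjoint hypersurfaces
\[
F = \{\eta = \zeta = 0\}, \qquad D = \{\xi = s = 0\}.
\]
The first is a section of $f$, with normal bundle $L^{-1}$. The second is a $\CP{1}$-bundle over $C$. The map $[\xi:\zeta] = [s\zeta:\eta]$ presents $X$ as the blow-up of $\PP(L \oplus \OO)$ along a copy of $C$, with exceptional divisor $D$. Hence $X$ is rational and simply connected. Its cohomology is torsion-free, and $H^2(X)$ is generated by $f^*H^2(Q)$, $F$ and $D$. Moreover, $\delta \mapsto [D|_\delta]$ is an isomorphism $H_1(C) \to H_3(X)$. We take $x = D$.

Choose an annulus $S^1 \times [0,1] \subset C$ whose core $\delta$ is non-separating, and trivialize $L$ smoothly near it. Then $s$ becomes a function, which can be used as a normal coordinate. After rescaling the trivialization we get a subset
\[
U = S^1 \times [0,1] \times \{w \in \C : |w| \leq 2\} \subset Q
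\]
over which $X$ has the equation $\xi\eta = w\zeta^2$. Write $t$ for the coordinate in $[0,1]$. For $w \neq 0$, identify the fibre with $\C \cup \{\infty\}$ by $v = \zeta/\xi$, so that $F = \{v = 0\}$. The circle action
\[
\lambda \cdot (\xi,\eta,\zeta) = (\lambda^{-1}\xi,\lambda\eta,\zeta)
\]
is defined on all fibres. On the smooth ones it is the rotation $v \mapsto \lambda v$.

Let $\lambda: [0,1] \to S^1$ be a smooth loop of degree two, equal to $1$ near the endpoints. The corresponding loop of rotations is contractible in $SO(3) \subset PSL_2(\C)$. So there is a smooth map $G: [0,1] \times (0,2] \to SO(3)$ such that $G(t,r)$ is rotation by $\lambda(t)$ for $r \leq 1$, and is the identity if $r$ is near $2$ or $t$ is near $0$ or $1$. Let $\phi$ act on the fibres of $f$ as follows: by $\lambda(t)$ where $|w| \leq 1$, by $G(t,|w|)$ where $w \neq 0$, and trivially outside $U$. This defines a diffeomorphism of $X$ with $f\phi = f$ and $\phi(D) = D$. It is a version of the twists in \cite{mcduff87,smith-ward}. The difference is that it runs along a loop in the discriminant curve, so that the base $Q$ need not have any odd cohomology.

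\begin{lemma} \label{th:moves}
The map $\phi$ acts trivially on $H^*(X)$, and for all $k \in \Z$
\[
\sigma_*[\phi^k(F)] - \sigma_*[F] = \pm k\, \tau[D|_\delta].
\]
\end{lemma}

\proof The sections $F$ and $\phi^k(F)$ agree except over the part of $U$ where $|w| \geq 1$. That part is the product of a torus, with coordinates $S^1$ and $\arg w$, and the square $[0,1] \times [1,2]$. There $\phi^k(F)$ is the graph of the map $(t,r) \mapsto G(t,r)^k(0)$, which sends the boundary of the square to $0$. The connecting homomorphism $\pi_2(S^2) \to \pi_1(SO(2))$ of the fibration $SO(3) \to S^2$ is multiplication by $\pm 2$, and $\lambda^k$ has degree $2k$. So our map has degree $\pm k$. It follows that
\[
[\phi^k(F)] - [F] = \pm k[\partial Y] \in H_4(X \setminus D),
\]
where $Y = f^{-1}(S^1 \times \{\frac12\} \times \{|w| \leq 1\})$. Now $Y$ is a smooth five-manifold which meets $D$ transversally in $D|_\delta$. Lemma \ref{th:crossing} gives the formula.

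We have also shown that $\phi(F)$ is homologous to $F$ in $X$. Hence $\phi$ acts trivially on $H^2(X)$, and by duality on $H^4(X)$. It preserves the restriction of $D$ to any loop in $C$, with its orientation, so it acts trivially on $H_3(X)$. \qed

\begin{remark}
Let $e$ be the generator of $H^1$ of the mapping torus of $\phi$. In the language of \cite{seidel98}, the cohomology ring of the mapping torus is a one-dimensional deformation of $H^*(X)$. The lemma says that the relation $DF = 0$ is deformed to $DF = \pm e \cdot \mathrm{PD}[D|_\delta]$. This is the deformation which the holomorphic curves will exclude.
\end{remark}

\begin{lemma} \label{th:deform}
For every $k$, $(\phi^k)^*\omega$ is deformation equivalent to $\omega$.
\end{lemma}

\proof We use Thurston's argument, in the form given by Gompf \cite{gompf}. Let $J$ be the complex structure of $X$, and $\omega_Q$ a K\"ahler form on $Q$. The derivative of $\phi$ is complex linear on $\ker(df)$. On the smooth fibres this holds because $\phi$ is fibrewise holomorphic. Near the singular fibres it holds because $\phi$ is the restriction of a fibrewise linear map of the ambient $\CP{2}$-bundle. Hence $((\phi^k)^*\omega)(u,Ju) > 0$ for all nonzero $u \in \ker(df)$. On the other hand $(f^*\omega_Q)(u,Ju) \geq 0$, with equality only on $\ker(df)$. By compactness of the unit tangent bundle,
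\[
(\phi^k)^*\omega + Kf^*\omega_Q = (\phi^k)^*(\omega + Kf^*\omega_Q)
\]
tames $J$ for large $K$. The right-hand side is symplectic for all $K \geq 0$. So we first increase $K$, and then move linearly to $\omega$ through forms which tame $J$. \qed

\section{Blowing up braided tori} \label{sec:tori}

Let $T = \R^2/\Z^2$ be the square torus, with coordinates $\theta_1,\theta_2$. Let $\Delta = \{|w| < 6\} \subset \C$, with the standard area form.

\begin{lemma} \label{th:surface}
There is a rational surface $Z$, with a K\"ahler form of integral class, which contains $T \times \Delta$ as an open K\"ahler submanifold. Here $T$ carries the form $a\,d\theta_1 \wedge d\theta_2$ for some $a>0$.
\end{lemma}

\proof Choose a conformal metric of rational area on $\CP{1}$ which is invariant under $z \mapsto -z$. We require it to be flat near the two fixed points, and on some disc which is disjoint from its image. Give $T$ the flat metric of area one. The quotient $(T \times \CP{1})/{\pm 1}$ has eight ordinary double points. Its minimal resolution $Z$ maps to $T/{\pm1} \cong \CP{1}$ with general fibre $\CP{1}$, so it is rational. As in the Kummer construction, the product form can be modified in small neighbourhoods of the double points to give a K\"ahler form on $Z$, for which the exceptional curves have any sufficiently small area. Take that area to be rational, and multiply the form by a large and sufficiently divisible integer. \qed

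Give $S^2$ an area form of total area $2$, and let $H: S^2 \to [0,2]$ generate the rotation of period one. Let $\Omega$ be the product form on $Z \times S^2$. Put $z_1 = 0$ and $z_2 = 4$. For a smooth loop $\gamma: \R/\Z \to \{|w| \leq 2\}$, consider the following functions on $T \times \Delta \times S^2$:
\[
\mu_\gamma = \pi|w - \gamma(\theta_1)|^2 + H, \qquad
\mu_j = \pi|w - z_j|^2 + 2 - H \quad (j = 1,2).
\]
Each set $\{\mu_j < 2\}$ is a symplectically embedded product of $T$ with an open ball in $\C^2$, on which $\mu_j$ is $\pi$ times the square of the radius. The same is true for $\mu_\gamma$. Indeed, the map
\[
(\theta_1,\theta_2,w) \longmapsto \big(\theta_1,\; \theta_2 + a^{-1}\mathrm{Im}(\bar w\,\gamma'(\theta_1)),\; w + \gamma(\theta_1)\big)
\]
is a symplectomorphism of $T \times \C$, and it pulls $\mu_\gamma$ back to $\pi|w|^2 + H$.

Let $0 < c \leq 1$. The sets $\{\mu_1 \leq 1\}$ and $\{\mu_2 \leq 1\}$ are disjoint. At a point where $\mu_\gamma \leq c$ and $\mu_j \leq 1$, adding the two inequalities gives
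\[
\pi|w - \gamma(\theta_1)|^2 + \pi|w - z_j|^2 \leq c - 1.
\]
Therefore the three closed sets are pairwise disjoint, \emph{unless $c = 1$ and $\gamma$ passes through $0$}. In all other cases we call $(\gamma,c)$ admissible.

For an admissible pair, remove the interiors of the three sets and collapse the Hopf circles in their boundaries. The result is the symplectic blow-up $N(\gamma,c)$ of $Z \times S^2$ along three tori. It is simply connected, and it depends smoothly on $(\gamma,c)$. Write $D$, $E_1$, $E_2$ for the exceptional divisors belonging to $\mu_\gamma$, $\mu_1$, $\mu_2$. There is a smooth blow-down map $\beta: N(\gamma,c) \to Z \times S^2$, which is the identity outside slightly larger sublevel sets. The symplectic class is
\begin{equation} \label{eq:class}
\beta^*[\Omega] - cD - E_1 - E_2.
\end{equation}
In particular it is integral for $c = 1$. From now on we use the loops $\gamma_k(\theta) = 2e^{2\pi i k\theta}$, $k \geq 0$, and write $N_k = N(\gamma_k,1)$ and $N = N_0$.

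\begin{remark}
Braiding parallel tori in an elliptic surface goes back to Fintushel and Stern \cite{fintushel-stern}. The role of the value $c = 1$ is modelled on the fragility of squared Dehn twists \cite{seidel08}, which also underlies the examples in \cite{seidel14}.
\end{remark}

\begin{lemma} \label{th:kaehler}
For $0 < c \leq 1$, $N(\gamma_0,c)$ is symplectomorphic to the complex blow-up of $Z \times \CP{1}$ along three disjoint elliptic curves, with a K\"ahler form.
\end{lemma}

\proof The loop $\gamma_0$ is constant. So the three sets are products of $T$ with balls in $\Delta \times S^2$, which lie over disjoint discs centred at $0$, $2$ and $4$. Rotating $S^2$ moves the ball over $2$ to the pole $H = 2$, while it stays disjoint from the other two. By Moser's theorem this does not change the blow-up. Choose the complex structure on $S^2$ so that the standard Darboux chart on $\{H > \frac12\}$ is holomorphic. Then the three balls, and slightly larger ones, are embedded holomorphically as well as symplectically. The symplectic blow-up of such a ball is the complex blow-up with a K\"ahler form, which is unchanged outside the larger ball \cite[\S5]{mcduff-polterovich}. Now take the product with $T$. \qed

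\begin{lemma} \label{th:paths}
There are smooth paths $\omega_{k,c}$ of symplectic forms on $N$, with $(N,\omega_{k,c}) \cong N(\gamma_k,c)$, which satisfy {\rm (1)} and {\rm (2)} of Theorem \ref{th:limits}. The resulting diffeomorphisms $N_k \cong N$ preserve the class $D$, the class of a fibre of $E_j \to T$, and the class of $\{\mathit{point}\} \times S^2$.
\end{lemma}

\proof Trivialize the family $N(\gamma_0,c)$ smoothly, and call the resulting forms $\omega_{0,c}$. For $k \geq 1$, the pair $((1-r)\gamma_0 + r\gamma_k,\,c)$ is admissible for all $(r,c) \in [0,1] \times (0,1]$ except the boundary point $(\frac12,1)$. The remaining parameter space deformation retracts onto the edge $r = 0$, so the trivialization extends over it. Define $\omega_{k,c}$ to be the form at $(1,c)$. The classes listed in the lemma, as well as $\beta^*[\Omega]$ and the $E_j$, are constant in this trivialization. By \eqref{eq:class} the symplectic class is independent of $r$. For $c<1$, letting $r$ run through $[0,1]$ gives an isotopy. \qed

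\section{Curves of minimal area} \label{sec:curves}

In this section $(M,\omega)$ is a closed simply connected symplectic six-manifold, and $[\omega]$ is integral.

\begin{defn} \label{def:minimal}
A submanifold $E \subset M$ is a \emph{minimal hypersurface} in the class $A \in H_2(M)$ if $\omega(A) = 1$, and if there is an $\omega$-compatible almost complex structure $J$, integrable near $E$, such that:
\begin{enumerate}
\item $E$ is a complex hypersurface, isomorphic to $W \times \CP{1}$ for a closed Riemann surface $W$;
\item the holomorphic spheres in $E$ which represent $A$ are exactly the fibres of $E \to W$;
\item the normal bundle of $E$ has degree $-1$ on these fibres.
\end{enumerate}
\end{defn}

We regard $E$ as a ruling, with the complex orientation. It is full. To see this, note that the transfer $H^1(E) \to H^3(M)$ followed by restriction to $E$ is multiplication with the Euler class of the normal bundle, and this is an isomorphism $H^1(E) \to H^3(E)$. Note also that if $x$ is dual to a submanifold disjoint from $E$, then \eqref{eq:relation} holds with $y = E$.

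\begin{prop} \label{th:persistence}
Any two minimal hypersurfaces in the same class $A$ are cobordant as rulings.
\end{prop}

\proof For a compatible $J$, let $\moduli(A,J)$ be the space of $J$-holomorphic maps $\CP{1} \to M$ in the class $A$. Call $J$ regular if the linearized Cauchy--Riemann operator is onto at each of them. Every nonconstant holomorphic sphere has area at least $1 = \omega(A)$. Hence all elements of $\moduli(A,J)$ are simple, and no bubbling can occur, for any compatible $J$. We use the following standard consequences \cite[Theorems 3.1.6, 3.1.8 and 5.3.1]{mcduff-salamon}. For regular $J$, the quotient $\moduli(A,J)/PSL_2(\C)$ is a closed oriented manifold of dimension $\dim M + 2\langle c_1(M),A\rangle - 6$. For a generic path between two regular structures, the parametrized moduli space is a compact oriented cobordism between these manifolds.

By Definition \ref{def:minimal}, $\langle c_1(M),A \rangle = 1$, so the dimension is two. Thus
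\[
P(J) = \moduli(A,J) \times_{PSL_2(\C)} \CP{1},
\]
with its evaluation map, is a ruling whose cobordism class is independent of the regular structure $J$.

It remains to show that a structure $J$ as in Definition \ref{def:minimal} is regular, with $P(J) = E$. Since $E \cdot A = -1$, positivity of intersections forces every $J$-holomorphic sphere in the class $A$ to lie in $E$. It is therefore a fibre. The normal bundle of a fibre in $M$ is $\OO \oplus \OO(-1)$. Since $J$ is integrable nearby, the linearized operator is the Dolbeault operator of $\OO(2) \oplus \OO \oplus \OO(-1)$. This is onto, and the orientation which it induces is the complex one. \qed

\section{The main computation} \label{sec:main}

Fix $k \geq 1$. We apply the previous sections to $M = N_k$, with $x = D$.

Let $U_j = \{|w - z_j| < 1\}$. The loop $\gamma_k$ has distance at least $2$ from $z_j$, so the set $\{\mu_{\gamma_k} \leq 1\}$ does not meet $T \times U_j \times S^2$. Hence the part of $N_k$ over $T \times U_j$ is disjoint from $D$, and has the form $T \times B_j$, where $B_j$ is a one-point blow-up of $U_j \times S^2$. In $B_j$ we have the exceptional sphere $e_j$, and the proper transform $e_j'$ of $\{z_j\} \times S^2$. Both are symplectic spheres of area $1$ and self-intersection $-1$. Their sum is homologous in $B_j$ to $\{\mathit{point}\} \times S^2$. Set
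\[
E_j = T \times e_j, \qquad E_j' = T \times e_j'.
\]
Each of these four submanifolds is a minimal hypersurface. Indeed, by the symplectic neighbourhood theorem there is a compatible complex structure near the sphere in $B_j$ which makes it holomorphic. Take the product with the complex structure of $T$, and extend it to a compatible almost complex structure on $N_k$. Condition (2) holds because a holomorphic map from a sphere to $T$ is constant.

Since $H_3(Z \times S^2) = 0$, the blow-up formula gives
\[
H_3(N_k) = H_3(D) \oplus H_3(E_1) \oplus H_3(E_2),
\]
with each summand isomorphic to $\Z^2$. For a loop $\ell$ in $T$, the cycle $\ell \times e_j + \ell \times e_j'$ is homologous to a cycle $\ell \times \{w\} \times S^2$ lying in the region where $\beta$ is a diffeomorphism. That cycle represents the transfer of a class in $H_3(Z \times S^2)$, so it is null-homologous. Hence $I(E_j') = I(E_j)$. Put $I_k = I(E_1) + I(E_2)$, so that
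\[
H_3(N_k)/I_k \cong H_3(D) \cong \Z^2.
\]
Let $d$ be the class of the restriction of $D \to T$ to the circle $\{\theta_1 = 0\}$. It is a primitive element of this quotient.

\begin{lemma} \label{th:linking}
In $H_4(\widehat N_k)/\tau I_k$,
\[
\rho(E_1) + \rho(E_1') - \rho(E_2) - \rho(E_2') = \pm k\,\tau(d).
\]
\end{lemma}

\proof Let $w_1 = \frac34$, $w_2 = \frac{13}4$, and $V_j = T \times \{w_j\} \times S^2$. On $V_j$ the three functions $\mu$ exceed $\frac32$, so we may assume that $\beta$ is the identity there. In $T \times B_j$, and hence in $N_k \setminus D$, we have $[E_j] + [E_j'] = [V_j]$. So the left-hand side is represented by $\sigma_*[V_1] - \sigma_*[V_2]$.

Consider $Y = \beta^{-1}(T \times [w_1,w_2] \times S^2)$. It is disjoint from $E_1$ and $E_2$, and is cut out by the function $\mathrm{Im}(w \circ \beta)$. Away from the exceptional divisors this function is a submersion. On $D$ it equals $2\sin(2\pi k\theta_1)$. The points of $Y \cap D$ are those with $k\theta_1 \in \Z$, and there its $\theta_1$-derivative is positive. Hence $Y$ is a smooth five-manifold transverse to $D$, and $[Y \cap D] = \pm kd$. Its boundary is $\pm(V_1 - V_2)$. Now apply Lemma \ref{th:crossing}. \qed

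\begin{prop} \label{th:distinct}
Let $k,l \geq 1$. If there is a symplectomorphism $(N,\omega_{k,1}) \to (N,\omega_{l,1})$ which acts trivially on $H^2(N)$, then $k = l$.
\end{prop}

\proof View it as a map $g: N_k \to N_l$. The group $H_2(N)$ is torsion-free, so $g$ acts trivially on it. By Lemma \ref{th:paths}, $g$ preserves the class $D$, and the homology classes of the $e_j$ and $e_j'$. Since it preserves $D$, it lifts to an isomorphism of circle bundles $\hat g: \widehat N_k \to \widehat N_l$, and $\hat g_*\tau = \tau g_*$.

Let $E$ be one of the four minimal hypersurfaces in $N_k$, and $\tilde E$ its counterpart in $N_l$. Then $g(E)$ and $\tilde E$ are minimal hypersurfaces in the same class, and \eqref{eq:relation} holds with $y = \tilde E$. By Propositions \ref{th:persistence} and \ref{th:cobordism},
\[
g_*I(E) = I(\tilde E), \qquad \hat g_*\rho(E) = \rho(\tilde E).
\]
The first equation shows that $g$ induces an isomorphism $H_3(N_k)/I_k \to H_3(N_l)/I_l$. By the second equation, Lemma \ref{th:linking} and the injectivity of $\tau$, this isomorphism takes $kd$ to $\pm ld$. Since $d$ is primitive on both sides, $k = l$. \qed

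\section{Conclusion}

\proof[Proof of Theorem \ref{th:fano}]
In view of Lemmas \ref{th:moves} and \ref{th:deform}, only the last statement remains. By Moser's theorem it suffices to show that $\phi^k$ is not isotopic to a symplectomorphism of $(X,\omega)$ unless $k = 0$.

Let $A$ be the class of $\{\mathit{point}\} \times \CP{1}$ in $F \cong Q$. The normal bundle $L^{-1}$ of $F$ has degree $-1$ on it, so $\omega(A) = \langle c_1(X),A\rangle = 1$. By projecting to $Q$ one sees that these lines are the only holomorphic spheres in $F$ which represent $A$. So $F$ is a minimal hypersurface. It is disjoint from $D$, and $I(F) = 0$.

Suppose that $\phi^k$ is isotopic to a symplectomorphism $g$. Then $g(F)$ is a minimal hypersurface in the class $A$. It is cobordant to $F$ by Proposition \ref{th:persistence}, and to $\phi^k(F)$ by means of the isotopy. Proposition \ref{th:cobordism} gives $\sigma_*[\phi^k(F)] = \sigma_*[F]$. By Lemma \ref{th:moves}, $k\,\tau[D|_\delta] = 0$. Since $\tau$ is injective and $[D|_\delta]$ has infinite order, $k = 0$. \qed

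\proof[Proof of Theorem \ref{th:limits}]
The paths of Lemma \ref{th:paths} satisfy (1) and (2). We will obtain (3) by passing to a subsequence. Let $b = [\omega_{0,1}]$, and let $\Gamma$ be the group of automorphisms of the lattice $H^2(N)$ which fix $b$ and preserve the quadratic form $u \mapsto u^2b$. By Lemma \ref{th:kaehler}, $b$ is a K\"ahler class on a rational variety, where all of $H^2$ has type $(1,1)$. By the Hodge index theorem the quadratic form is definite on the orthogonal complement of $b$. Hence $\Gamma$ is finite.

Any symplectomorphism between two of the forms $\omega_{k,1}$ induces an element of $\Gamma$. Suppose that more than $|\Gamma|$ of the forms with $k \geq 1$ were symplectomorphic to a fixed one. Then two of these symplectomorphisms would induce the same element of $\Gamma$. Composing one with the inverse of the other would contradict Proposition \ref{th:distinct}. So the $\omega_{k,1}$ represent infinitely many symplectomorphism types.

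Only finitely many of these types are K\"ahler. If $\omega_{k,1}$ is K\"ahler for some complex structure, then $b$ is the first Chern class of an ample line bundle. Its Hilbert polynomial is independent of $k$ by Riemann--Roch, because deformation equivalent forms have the same Chern classes. Matsusaka's theorem \cite{matsusaka} provides an integer $m$, depending only on the Hilbert polynomial, such that the $m$-th power of the line bundle is very ample. So all these complex manifolds embed into one projective space, with the same Hilbert polynomial. The smooth subvarieties with that Hilbert polynomial form finitely many connected families. By Moser's theorem, the symplectomorphism type of the Fubini--Study form is constant in each family. It is the type of $m\omega_{k,1}$, since cohomologous K\"ahler forms on one complex manifold are isotopic.

Now keep $k = 0$, select one index for each of the non-K\"ahler types, and renumber. \qed

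In particular, the space of symplectic forms on $N$ modulo all diffeomorphisms is not Hausdorff. A single path of K\"ahler forms has infinitely many limits in it. The examples also propagate to every higher dimension.

\begin{theorem}
Let $r \geq 1$, and give $\CP{r}$ the Fubini--Study form in the class $c_1$. Then Theorems \ref{th:fano} and \ref{th:limits} hold for the products $X \times \CP{r}$ and $N \times \CP{r}$.
\end{theorem}

\proof Let $M$ be $X$ or one of the $N_k$. The circle bundle over $M \times \CP{r}$ is $\hM \times \CP{r}$. We have $H_3(M \times \CP{r}) = H_3(M)$, and $H_4(\hM)$ is a direct summand of $H_4(\hM \times \CP{r})$. So $\tau$ remains injective, and Lemmas \ref{th:moves} and \ref{th:linking} apply to the full rulings $E \times \{\mathit{point}\}$.

The moduli spaces in the proof of Proposition \ref{th:persistence} now have dimension $2 + 2r$. Let $u$ be the hyperplane class of $\CP{r}$. Since $\langle u,A \rangle = 0$, the class $\ev^*u$ is pulled back from a unique line bundle $\mathcal L$ on the moduli space. Restrict the family of spheres to the zero set of a transverse section of $\mathcal L^{\oplus r}$. This gives a ruling. The same can be done over a parametrized moduli space, so the cobordism class of the ruling depends only on the symplectic form, $A$ and $u$. For the product almost complex structure we may take it to be $E \times \{\mathit{point}\}$.

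The symplectomorphisms in Proposition \ref{th:distinct} and in the proof of Theorem \ref{th:fano} act trivially on $H^2$. They therefore preserve $u$, and these cobordisms can be used in place of Proposition \ref{th:persistence}. The rest is unchanged, with the quadratic form $v \mapsto v^2b^{r+1}$ in the definition of $\Gamma$. \qed

Our method says nothing about four-manifolds outside the range of \cite{mcduff98}. We also have not been able to combine the two theorems. The construction of $N_k$ needs a large neighbourhood of a symplectic torus with trivial normal bundle in $Z$, and the resulting forms are not monotone. This leaves the following problem.

\begin{question}
Let $\omega$ be a K\"ahler form in the class $c_1$ on a Fano threefold. Is every symplectic form which is cohomologous and deformation equivalent to $\omega$ symplectomorphic to it?
\end{question}

\end{document}
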